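\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,array}
\usepackage[margin=27mm]{geometry}
\newcommand{\G}{\bar{G}}
\newcommand{\Hb}{\bar{H}}
\newcommand{\Lb}{\bar{L}}
\newcommand{\Mb}{\bar{M}}
\newcommand{\Nb}{\bar{N}}
\newcommand{\Pb}{\bar{P}}
\newcommand{\Ub}{\bar{U}}
\newcommand{\e}{\epsilon}
\newcommand{\s}{\sigma}
\renewcommand{\O}{\Omega}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\fpr}{{\rm fpr}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\PO}{{\rm P}\Omega}
\newcommand{\F}{\mathbb{F}}
\newtheorem{theorem}{Theorem}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{remk}{Remark}
\newtheorem*{defn}{Definition}

\begin{document}

\title{The base sizes of the non-standard almost simple primitive groups}
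\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite almost simple primitive permutation group with base size $b(G)$. If $G$ is non-standard then $b(G)\le 7$, and Burness has classified the groups with $b(G)=6$. In this paper we determine $b(G)$ exactly for all but finitely many non-standard groups, with no restriction on the rank, the characteristic or the outer automorphisms in $G$. In particular, we classify the non-standard groups with a base of size two, up to finitely many exceptions. The most delicate point stabilizers are the centralizers of Chevalley involutions and their analogues in characteristic two. Here the answer depends on the rational form of the stabilizer and on the outer automorphisms present.
\end{abstract}

\maketitle

\section{Introduction}

Let $G\le{\rm Sym}(\O)$ be a finite permutation group. A \emph{base} for $G$ is a set of points that only the identity fixes pointwise, and the \emph{base size} $b(G)$ is the least size of a base. If $G$ is transitive with point stabilizer $H$, then $b(G)$ is the least number of conjugates of $H$ with trivial intersection. We study this invariant for almost simple primitive groups, which divide into two classes.

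\begin{defn}
An almost simple primitive group is \emph{standard} if it is permutation isomorphic to one of the following:
\begin{itemize}
\item[(i)] a group with socle $A_n$, acting on subsets or partitions of $\{1,\ldots,n\}$;
\item[(ii)] a classical group acting on subspaces, or pairs of subspaces, of its natural module, or a symplectic group in even characteristic acting on quadratic forms.
\end{itemize}
Otherwise it is \emph{non-standard}. All classical descriptions of the socle are allowed in (ii), such as ${\rm L}_2(q)\cong\O_3(q)$ and ${\rm L}_2(q^2)\cong \O_4^-(q)$.
\end{defn}

Standard groups have unbounded base size. Cameron and Kantor \cite{CK} conjectured that non-standard groups have bounded base size, and Liebeck and Shalev \cite{LSh1} proved this. The optimal bound is $7$, attained only by ${\rm M}_{24}$ \cite{B07,BGS1,BLS,BOW}. In \cite{B18}, Burness classifies the non-standard groups with $b(G)=6$ and singles out the determination of $b(G)$ for all non-standard groups as one of the main problems in the area. It includes the non-standard case of Saxl's problem of classifying the primitive groups with $b(G)=2$.

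Exact results are available for alternating and sporadic socles \cite{BGS1,BOW}, for stabilizers in Aschbacher's collection $\mathcal{S}$ \cite{BGS2} (see also \cite{BW}), and for soluble stabilizers \cite{B21}. The closest work to ours is that of Burness, Guralnick and Saxl \cite{BGS3}, who solve the corresponding problem for simple algebraic groups in most cases. Their results guide the finite problem but do not settle it: they mostly exclude outer automorphisms, they transfer to finite groups only when the field is large in terms of the rank, and they leave the answer undecided whenever a generic stabilizer is finite and nontrivial.

We solve the problem up to finitely many exceptions. For $G_0$ of Lie type, write $G_0=(\G_\s)'$, where $\G$ is simple of adjoint type and $\s$ is a Steinberg endomorphism. We call $H$ a \emph{subfield subgroup of degree $k$} if $H=C_G(\psi)$ for a Steinberg endomorphism $\psi$ with $\psi^k=\s$. This includes twisted subgroups such as ${\rm U}_n(q^{1/2})<{\rm L}_n(q)$ and ${}^2F_4(q)<F_4(q)$, which have degree $2$.

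\begin{theorem}\label{t:main}
There is an absolute constant $N$ with the following property. Let $G$ be a non-standard almost simple primitive group with socle $G_0$ and point stabilizer $H$, and assume $|G|>N$.
\begin{itemize}
\item[{\rm (i)}] If $(G_0,H)$ is in Table \ref{tab:1}, then $b(G)$ is as given there.
\item[{\rm (ii)}] If not, then $b(G)=3$ when $H$ is parabolic, or a subfield subgroup of degree $2$, or one of the subgroups in Table \ref{tab:2}, or as in parts {\rm (i)--(iv)} of Theorem \ref{t:split}.
\item[{\rm (iii)}] In every other case, $b(G)=2$.
\end{itemize}
\end{theorem}

\begin{table}[ht]
$$\begin{array}{cll|cll}\hline
b(G)&G_0&\mbox{Type of }H&b(G)&G_0&\mbox{Type of }H\\ \hline
6&E_7(q)&P_7&4&E_6(q)&P_3,\,P_5\\
6&E_6(q)&P_1,\,P_6&4&E_6^\e(q)&P_{1,6},\,F_4\\
5&E_8(q)&P_8&4&F_4(q)&P_1,\,P_4,\,B_4,\,C_4\ (q\mbox{ even})\\
5&E_7(q)&P_1&4&{}^3D_4(q)&P_2\\
5&E_6^\e(q)&P_2&4&{\rm L}_6^\e(q)&\Sp_6(q)\\
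4&E_8(q)&P_1,\,P_7&4&\O_7(q)\ (q\mbox{ odd})&G_2(q)\\
4&E_7(q)&P_2,\,P_3,\,P_6&4&\Sp_6(q)\ (q\mbox{ even})&G_2(q)\\ \hline
\end{array}$$
\caption{The families with $b(G)\ge4$}\label{tab:1}
\end{table}

\begin{table}[ht]
$$\begin{array}{ll|ll}\hline
G_0&\mbox{Type of }H&G_0&\mbox{Type of }H\\ \hline
{\rm L}_n^\e(q),\ n\ge6&\GL^\e_{n/2}(q)\wr S_2,\ \GL_{n/2}(q^2)&E_8(q)&A_1E_7\\
{\rm L}_n^\e(q),\ n\ge8&\Sp_n(q)&E_7(q)&A_1D_6,\ E_6T_1\\
{\rm PSp}_n(q),\ n\ge8&\Sp_{n/2}(q)\wr S_2,\ \Sp_{n/2}(q^2)&E_6^\e(q)&A_1A_5,\ D_5T_1\\
{\rm PSp}_6(q)&\Sp_2(q)\wr S_3,\ \Sp_2(q^3)&F_4(q)&D_4,\ \tilde D_4\\
\PO_n^\e(q),\ n\ge10&\GL^\pm_{n/2}(q)&G_2(q)&A_2,\ \tilde A_2\\
\PO_8^+(q)&G_2(q)&{}^3D_4(q)&G_2\\ \hline
\end{array}$$
\caption{Some families with $b(G)=3$}\label{tab:2}
\end{table}

We say that $H$ is of \emph{Chevalley type} if it appears in Table \ref{tab:3}. Such a subgroup is of \emph{minus type} if the last column says so, and of \emph{plus type} otherwise. For $q$ odd these are the centralizers $H=C_G(\tau)$ of \emph{Chevalley involutions} $\tau$, that is, involutory automorphisms inverting a maximal torus of $\G$, and we use the same adjectives for $\tau$. Set
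$$I=\G_\s={\rm Inndiag}(G_0),\qquad D=G\cap I.$$
We call $D$ \emph{full} if $D/G_0$ contains every involution in $I/G_0$. This is automatic if $|I:G_0|$ is odd.

\begin{table}[ht]
$$\begin{array}{llll}\hline
G_0&\mbox{Type of }H&\mbox{Conditions}&\mbox{Minus type}\\ \hline
{\rm L}_n^\e(q)&O_n^\eta(q)&q\mbox{ odd},\ n\ge3&\eta=-\\
{\rm PSp}_{2m}(q)&\GL_m^\eta(q)&q\mbox{ odd},\ m\ge3&\eta=-\\
\PO_{2m}^\e(q)&O_m^\eta(q)\wr S_2,\ O_m(q)^2&m\ge4&\eta=-\\
\PO_{2m}^\e(q)&O_m^\eta(q^2)&m\ge4&\mbox{always}\\
E_7(q)&A_7^\eta&&\eta=-\\
E_8(q);\ {}^3D_4(q)&D_8;\ A_1^4&&\mbox{never}\\
E_6^\e(q);\ F_4(q)&C_4;\ A_1C_3&q\mbox{ odd}&\mbox{never}\\
G_2(q),\ {}^2G_2(q)&A_1\tilde A_1&&\mbox{never}\\ \hline
\end{array}$$
\caption{The subgroups of Chevalley type}\label{tab:3}
\end{table}

\begin{theorem}\label{t:split}
Let $G$ be as in Theorem \ref{t:main}, with $H$ of Chevalley type. Then $b(G)\le3$, with equality if and only if one of the following holds:
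\begin{itemize}
\item[{\rm (i)}] $H$ is of minus type and $D$ is full.
\item[{\rm (ii)}] $G_0=\PO^+_{2m}(q)$ with $m$ even and $q$ odd, $H=C_G(\tau)$ is of minus type, and $D=\langle G_0,\tau\tau_+\rangle$, where $\tau_+$ is a Chevalley involution of plus type.
\item[{\rm (iii)}] $q$ is odd, $H$ is of plus type, $D$ is full, $G\ne D$, and $G_0$ is symplectic, orthogonal, or ${\rm L}_n^\e(q)$ with $n$ a power of $2$.
\item[{\rm (iv)}] $q$ is even, $G_0=\O_{2m}^+(q)$, $H$ is of plus type and $G$ contains a graph automorphism.
\end{itemize}
\end{theorem}

\begin{remk}
\mbox{}
\begin{itemize}
\item[(a)] We do not compute $N$, so the theorems say nothing about any individual group. Some exceptions are unavoidable: for example, ${\rm U}_6(2).2$ has a non-standard action with base size $5$ \cite{B07}.
\item[(b)] The type of a subgroup of a classical group is as in \cite{KL}. For exceptional groups we give the identity component of the corresponding subgroup of $\G$, and all its rational forms are included. Parabolic subgroups are labelled by the deleted nodes of the diagram of $\G$, in Bourbaki's numbering. The parabolic novelties in $\Sp_4(q)$ and $\PO_8^+(q)$ are covered by Theorem \ref{t:main}(ii).
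\item[(c)] The dependence on $G$ in Theorem \ref{t:split} has a prototype in the dihedral actions of ${\rm L}_2(q)$, treated in \cite[Section 4]{B21}.
\end{itemize}
\end{remk}

The following is immediate.

\begin{corol}
With finitely many exceptions, a non-standard group has $b(G)\le4$ unless its socle is $E_6^\e(q)$, $E_7(q)$ or $E_8(q)$, and it has $b(G)\le 3$ if its socle is classical of dimension at least $8$.
\end{corol}

We now outline the proof. In bounded rank we pass from $\G$ to $G$ by counting points. This uses the generic base sizes in \cite{BGS3}, which we extend to graph automorphisms and to the cases left open there. In large rank we use the probabilistic method of \cite{LSh1}. These arguments occupy Sections \ref{s:pre}--\ref{s:nonpar}.

Neither method decides the subgroups of Chevalley type, which are treated in Section \ref{s:chev}. For $q$ odd, our starting point is \cite[Theorem 8]{BGS3}: the generic two-point stabilizer in $\G$ is the $2$-torsion of a maximal torus, but there is one regular suborbit. Over $\F_q$ the question becomes one about elements with centralizers of odd order. For $q$ even we construct bases inside a subgroup $A_1^r$, using an information set of a binary code. The matching lower bounds come from degenerating a pair of points to a Levi subgroup, in the spirit of Kostant and Rallis \cite{KR}. No computer calculations are used beyond those in the cited results.

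Our notation for simple groups follows \cite{KL}. Throughout, $p$ is the characteristic, $r$ is the rank of $\G$, $A={\rm Aut}(G_0)$ and $H_0=H\cap G_0$. For a classical group, $V$ is the natural module and $n=\dim V$. We write $\nu(x)$ for the codimension of the largest eigenspace of $x$ over the algebraic closure. The group of automorphisms of the algebraic group $\G$ is $\bar A$, and an element of $A$ is \emph{algebraic} if it is induced by an element of $\bar A$. A \emph{graph automorphism} is an algebraic element outside $I$.

\section{Preliminaries}\label{s:pre}

If $G_0=A_n$ and $n>12$ then $b(G)=2$ by \cite{BGS1}, so we may assume that $G_0$ is of Lie type. Any infinite sequence of counterexamples has a subsequence in which either $\G$ has fixed type and $q\to\infty$ (\emph{bounded rank}), or $G_0$ is classical and $n\to\infty$ (\emph{large rank}). \emph{All statements about $G$ below are asserted for all but finitely many members of such a sequence.} Implied constants may depend on $r$ in bounded rank, and are absolute in large rank. In estimates for Suzuki and Ree groups, $q$ is to be replaced by $q^{1/2}$.

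Let $\fpr(x)=|x^{G_0}\cap H|/|x^{G_0}|$ be the proportion of points fixed by $x$. As in \cite{LSh1}, the probability that $c$ random points do not form a base is at most
$$Q(G,c)=\sum_{x\in G}\fpr(x)^c=\sum_{x\in H}\fpr(x)^{c-1},$$
where both sums run over the elements of prime order.

In bounded rank, the results of \cite{Asch,CST,K1,K2,LS1,LS2} show that we may assume one of the following:
\begin{itemize}
\item[(I)] $|H_0|$ is bounded.
\item[(II)] $H$ is a subfield subgroup of prime degree.
\item[(III)] $G_0$ is classical and $H\in\mathcal S$.
\item[(IV)] $H=N_G(\Hb)$ for a $\s$-stable self-normalizing subgroup $\Hb<\G$ of positive dimension. Here $\Hb$ is parabolic, or geometric (if $\G$ is classical), or maximal (if $\G$ is exceptional), or the normalizer of a maximal torus in $B_2$, $G_2$ or $F_4$, or $(\G,\Hb^0)$ is one of
$$(E_6,D_5T_1),\ (F_4,B_2^2)_{p=2},\ (D_4,G_2),\ (D_4,A_2T_2),\ (D_4,A_2)_{p\ne3}.$$
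\end{itemize}

In case (I) we have $|H|=O(\log q)$, and nontrivial classes have size at least $q^{1/2}$, so $Q(G,2)\to0$. For $H\in\mathcal S$, in any rank, \cite[Theorem 1]{BGS2} gives $b(G)=2$ apart from finitely many groups, the two families of type $G_2(q)$ in Table \ref{tab:1} (where $b(G)=4$), and subfield subgroups of degree $2$. We discard (I) and (III) from now on.

In case (IV), put $X=\G/\Hb$ and $\Nb=N_{\bar A}(\Hb)$. We say that $c$ is \emph{good} if $c$ generic $\G$-conjugates of $\Nb$ intersect trivially.

\begin{lem}\label{l:transfer}
Assume bounded rank and case {\rm (IV)}.
\begin{itemize}
\item[{\rm (i)}] If every $c$-tuple in $X$ has infinite stabilizer in $\G$, then $b(G)>c$.
\item[{\rm (ii)}] If $c$ is good and $c\dim X>\dim\G$, then almost every $c$-tuple in $\O$ is a base.
\end{itemize}
\end{lem}

\begin{proof}
The number of $\s$-fixed points of a nontrivial connected $\s$-stable subgroup tends to infinity with $q$, while $|I:G_0|$ is bounded. This gives (i).

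The tuples $(g_i)\in\G^c$ with $\bigcap\Nb^{g_i}\ne1$ lie in a proper subvariety. Its degree is bounded independently of $p$, since the subgroups in (IV) form finitely many constructible families. By the Larsen--Pink inequality \cite[Section 4]{LP}, it contains $o(|G_0|^c)$ points of $G_0^c$. So almost no $c$-tuple in $\O$ is fixed by a nontrivial algebraic element.

A non-algebraic subgroup of prime order $\ell$ is generated by the restriction of some $\psi$ with $\psi^\ell=\s$. It fixes at most $|X_\psi|=O(q^{\dim X/\ell})$ points. There are $O(\ell q^{(1-1/\ell)\dim\G})$ such elements, and $\ell=O(\log q)$. Their total contribution to $Q(G,c)$ is therefore $O(q^{-1/2}\log^2q)$.
\end{proof}

The proof does not use the maximality of $H$. The condition $c\dim X>\dim\G$ holds by inspection in every application below.

\begin{lem}\label{l:crit}
\mbox{}
\begin{itemize}
\item[{\rm (i)}] Let $\Lb$ be a reductive group, possibly disconnected, acting on an irreducible variety $Y$. If $\dim x^{\Lb}<{\rm codim}\,C_Y(x)$ for all $x\in\Lb$ of prime order, then the generic stabilizer is trivial.
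\item[{\rm (ii)}] Suppose $\Hb$ is reductive. Then $c$ is good if every $x\in\Nb$ of prime order satisfies
\begin{equation}\label{e:crit}
\dim x^{\Hb}<(1-1/c)\dim x^{\G}.
\end{equation}
If $c$ generic conjugates of $\Hb$ intersect trivially, then it is enough to check \eqref{e:crit} for $x\notin\G$.
\item[{\rm (iii)}] If $\dim x^{\Hb}$ is less than the codimension of the fixed space of $x$ on ${\rm Lie}(\G)/{\rm Lie}(\Hb)$, then \eqref{e:crit} holds with $c=2$.
\end{itemize}
\end{lem}

\begin{proof}
This is the method of \cite{BGS3}. In (i), each of the countably many classes of elements of prime order has its fixed points in a proper subvariety. The points with trivial stabilizer form a constructible set, and this set is dense, as we see over an uncountable field. For (ii), apply the same argument to $X^c$, noting that $C_X(x)$ has codimension $\dim x^{\G}-\dim(x^{\G}\cap\Nb)$ and that $x^{\G}\cap\Nb$ is a finite union of $\Hb$-classes. For (iii), $x$ acts trivially on the tangent space of the $C_{\G}(x)$-orbit of the base point of $X$.
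\end{proof}

\section{Parabolic actions}\label{s:par}

\begin{prop}\label{p:par}
Theorem \ref{t:main} holds if $H$ is parabolic.
\end{prop}

\begin{proof}
The rank is bounded here. Any two parabolic subgroups contain a common maximal torus, so $b(G)\ge3$. Borel subgroups are soluble, and in that case $b(G)\le 3$ by \cite{B21}.

For the maximal parabolic subgroups of $E_6$, $E_7$ and $E_8$, other than $(E_6,P_4)$, \cite[Theorem 6]{BGS3} shows that, for the claimed value $c$, all $(c-1)$-point stabilizers in $\G$ are infinite and the generic $c$-point stabilizer is trivial. Lemma \ref{l:transfer} gives the result, except that graph automorphisms intervene for $(E_6,P_2)$. There $b(G)\le5$ by \cite[Theorem 1]{B18}.

For the remaining parabolic entries in Table \ref{tab:1} we have $3\dim X<\dim\G$. So only the upper bounds are left, and they are proved in the next three lemmas.
\end{proof}

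In all the remaining cases, $\Hb=\Ub\Lb$ is conjugate to its opposite. Fix two opposite points of $X$ and identify the open cell of $X$ with $\Ub$. Then $c$ is good if and only if $N_{\Nb}(\Lb)$ has trivial generic stabilizer on $\Ub^{c-2}$. Let $\delta(x)$ be the sum of the codimensions of the fixed spaces of $x$ on the levels of $\Ub$. Since ${\rm codim}\,C_{\Ub}(x)\ge\delta(x)$, Lemma \ref{l:crit}(i) shows that $c$ is good if
\begin{equation}\label{e:level}
\dim x^{\Lb}<(c-2)\delta(x)\quad\mbox{for all $x\in N_{\Nb}(\Lb)$ of prime order.}
\end{equation}

\begin{lem}\label{l:levels}
Condition \eqref{e:level} holds in the following cases, where the last column lists the $\Lb'$-modules in $\Ub$.
$$\begin{array}{llcll}\hline
\G&\Hb&c&\Lb'&\mbox{Modules}\\ \hline
D_4&P_2&4&A_1^3&2\otimes2\otimes2,\ 1\\
D_4&P_{1,3,4}&3&A_1&2,\,2,\,2,\,1,\,1,\,1,\,2\\
E_6&P_4&3&A_2A_2A_1&3\otimes3\otimes2,\ 3\otimes3\otimes1,\ 1\otimes1\otimes2\\
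E_6&P_{3,5}&3&A_1A_2A_1&2\otimes3\otimes1,\ 1\otimes3\otimes2,\ 2\otimes3\otimes2,\ 2,\ 2,\ 3\\
E_6&P_{1,6}&4&D_4&\mbox{the three $8$-dimensional modules}\\
F_4&P_2&3&A_1A_2&2\otimes6,\ 1\otimes6,\ 2\otimes1\\
F_4&P_3&3&A_2A_1&3\otimes2,\ 3\otimes3,\ 1\otimes2,\ 3\otimes1\\
F_4\ (p=2)&P_{1,4}&3&B_2&4,\,4,\,5,\,5,\,1,\,1\\
F_4\ (p=2)&P_{2,3}&3&A_1A_1&\mbox{see the proof}\\ \hline
\end{array}$$
\end{lem}

\begin{proof}
This is clear for $x\in Z(\Lb)$, so first let $x\in\Lb\setminus Z(\Lb)$. Let $a,a'\in\{0,1\}$ and $b,b'\in\{0,1,2\}$ be the values of $\nu(x)$ on the natural modules for the $A_1$ and $A_2$ factors. An $A_1$ factor contributes $2a$ to $\dim x^{\Lb}$, and an $A_2$ factor contributes $0,4,6$ for $b=0,1,2$. On a tensor product, $\nu(x_1\otimes x_2)\ge\nu(x_1)\dim V_2$. This gives $\delta(x)\ge4$ in the two $D_4$ cases, and
\begin{align*}
(E_6,P_4):\ &\delta(x)\ge\max(9a,6b,6b')+3\max(b,b')+a,\\
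(E_6,P_{3,5}):\ &\delta(x)\ge\max(3a,2b)+\max(3a',2b)+\max(6a,6a',4b)+a+a'+b,\\
(F_4,P_2):\ &\delta(x)\ge\max(6a,2j)+j+a,\ \mbox{ where $j=0,2,3$ for $b=0,1,2$},\\
(F_4,P_3):\ &\delta(x)\ge\max(3a,2b)+3\max(a,b)+a+b.
\end{align*}
Each of these implies \eqref{e:level}.

For $(E_6,P_{1,6})$, a long root element has $(\dim x^{\Lb},\delta(x))=(10,6)$. Any other element with $\nu(x)=2$ on one of the modules has class dimension $12$ and $\delta(x)\ge10$. The remaining elements have $\delta(x)\ge12$, with strict inequality if $x$ is regular.

For $(F_4,P_{1,4})$, each of the two $4$-dimensional modules occurs twice as a composition factor. So $\delta(x)\ge6,8,12$ when $\dim x^{\Lb}=4,6,8$. For $(F_4,P_{2,3})$, the long $A_1$ factor has seven $2$-dimensional composition factors in $\Ub$, and the exceptional isogeny gives the same for the short factor. Thus $\delta(x)\ge7>4$.

Now let $x\notin\Lb$. If $x$ has order $\ell$ and cyclically permutes $\ell$ modules of dimension $d$, then they contribute $(\ell-1)d$ to $\delta(x)$. An interchange of the factors of $d\otimes d$ has $\nu=d(d-1)/2$, and a cyclic shift of $2\otimes2\otimes2$ has $\nu=4$. It follows that $\dim x^{\Lb}\le u$ and $\delta(x)\ge v$ for one of the following pairs $(u,v)$:
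$$\begin{array}{ll@{\qquad}ll}
(D_4,P_2):&(3,2),(5,4),(6,4)&(D_4,P_{1,3,4}):&(1,3),(3,5),(4,6)\\
(E_6,P_4):&(8,9),(10,12)&(E_6,P_{3,5}):&(8,11)\\
(E_6,P_{1,6}):&(8,9),(16,11).
\end{array}$$
In each case $u<(c-2)v$.
\end{proof}

\begin{lem}
The value $3$ is good for $(G_2,P_1)$, and $4$ is good for $(F_4,P_4)$ if $p\ne2$.
\end{lem}

\begin{proof}
For $(G_2,P_1)$, the points of $X$ are the singular $1$-spaces of trace zero in the octonions. Three generic such vectors $v_i$ generate the algebra and have ${\rm tr}(v_iv_j)\ne0$ for $i\ne j$ and ${\rm tr}((v_1v_2)v_3)\ne0$. An automorphism with $v_i\mapsto\lambda_iv_i$ has $\lambda_i\lambda_j=\lambda_1\lambda_2\lambda_3=1$, so it is trivial.

For $(F_4,P_4)$ we have $\Lb=B_3T_1$. As an $\Lb$-variety, $\Ub$ is the sum of the faithful spin module and the $7$-dimensional module. Two generic spinors have stabilizer $\SL_3$. This acts on the second module as $3\oplus3^*\oplus1$, where two generic vectors have trivial stabilizer.
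\end{proof}

When $p=2$, the cases $(F_4,P_4)$ and $(F_4,P_1)$ are equivalent. This leaves two actions on long root subgroups, for which we use a twisted subsystem subgroup.

\begin{lem}
We have $b(G)\le3$ for $(G_2,P_2)$ and $b(G)\le4$ for $(F_4,P_1)$.
\end{lem}

\begin{proof}
Let $c=3$ or $4$, respectively. Let $\Mb$ be a $\s$-stable subgroup $A_2$ or $D_4$ generated by long root subgroups, chosen so that $M=\Mb_\s$ is $\SL_3^\e(q)$ with $(3,q-\e)=1$, or ${}^3D_4(q)$. Then $C_A(M)=Z(M)=1$.

The value $c$ is good for the action of $\Mb$ on its long root subgroups. For $D_4$ this is Lemma \ref{l:levels}. For $A_2$, three generic flags $(v_i,\lambda_i)$ have trivial stabilizer in ${\rm PGL}_3$, and a duality inverts the non-constant invariant
$$\lambda_1(v_2)\lambda_2(v_3)\lambda_3(v_1)/\lambda_1(v_3)\lambda_2(v_1)\lambda_3(v_2).$$

Moreover, $c$ generic long root subgroups generate $\Mb$. In $\SL_3$ they generate a connected irreducible group containing transvections, which is $\SL_3$. In $\SO_8$, write them as $\{1+\lambda N_i\}$. The $2$-spaces $W_i={\rm im}\,N_i$ have direct sum $V$, and the pairings between them are generic. So $N_1N_2N_3$ and $N_1N_2N_4$ act irreducibly on $W_1$, and the group generated is irreducible on $V$. By triality it is irreducible on all three $8$-dimensional modules. The only proper connected subgroup with this property is the adjoint $A_2$, which contains no long root subgroup.

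By Lemma \ref{l:transfer} and its proof, there are $c$ long root subgroups that are $\s$-stable, generate $\Mb$ and form a base for ${\rm Aut}(M)$. An element of $G$ fixing them normalizes $M$ and acts trivially on it, so it is trivial.
\end{proof}

\section{Non-parabolic actions}\label{s:nonpar}

In this section we prove Theorem \ref{t:main} when $H$ is not of Chevalley type. We also show that $b(G)\le3$ when $H$ is of Chevalley type and $G_0$ is classical or $E_7(q)$. In large rank, the bound $b(G)\le3$ holds for every non-standard group by \cite[Theorem 1.11]{LSh2}.

\subsection{Subfield subgroups}

\begin{lem}\label{l:sub}
Let $H$ be a subfield subgroup of prime degree $k$. If $k=2$ then $b(G)=3$. If $k\ge3$ and the rank is bounded, then $b(G)=2$.
\end{lem}

\begin{proof}
Put $q_0=q^{1/k}$. For the upper bounds we may assume that the rank is bounded and $q_0\to\infty$. Let $c=3$ if $k=2$, and $c=2$ otherwise. An algebraic element $x\in H$ with $d=\dim x^{\G}$ has $\fpr(x)=O(q_0^{(1-k)d})$. Since $(k-1)(c-1)\ge2$, its $H_0$-class contributes $O(q_0^{-d})$ to $Q(G,c)$. There are $O(q_0^r)$ such classes in $I$, each with $d\ge2r$, and boundedly many outside $I$. Their total contribution tends to $0$.

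Now consider the non-algebraic elements of order $\ell$, whose classes have size at least a constant times $|G_0|^{1-1/\ell}$. If $\ell\ne k$, then they induce non-algebraic automorphisms of $H_0$, so $H$ contains $O(\ell|H_0|^{1-1/\ell})$ of them. If $\ell=k$, then they have the form $\psi^iy$ with $y$ algebraic and $y^k=1$. Their number is $O(k|H_0|/q_0)$, and it is $O(q_0^{(\dim\G+r)/2})$ if $k=2$. In each case the contribution tends to $0$. For $k=2$ this uses $\dim\G>3r$, which holds because the case $\G=A_1$ is standard.

For the lower bound, let $k=2$ and work in the simply connected group $\tilde G$, of any rank. For $g\in\tilde G_\s$ put $x=g\psi(g)^{-1}$. Then $\psi(x)=x^{-1}$, so $C=C_{\tilde G}(x)^0$ is $\psi$-stable, and $C_\psi\le\tilde G_\psi\cap g\tilde G_\psi g^{-1}$. We must show that $C_\psi$ is not central.

If $C$ is not a torus, then $C_\psi$ contains a nontrivial unipotent element. Otherwise $x$ is regular semisimple and $|C_\psi|\ge(q_0-1)^r$, which suffices unless $q_0=2$ and the rank is large. In that case $x$ has boundedly many eigenvalues in $\F_4$, counted with multiplicity. So the $\psi$-split part of $C$ has bounded dimension and $|C_\psi|\to\infty$.
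\end{proof}

\subsection{Classical groups of large rank}

Put $\kappa=1$ if $G_0$ is linear or unitary, and $\kappa=1/2$ otherwise. For $x\in{\rm PGL}(V)$, let $\gamma(x)$ be the dimension of the centralizer in ${\rm End}(V)$ of a lift of $x$. We use the following standard estimates (see \cite[Section 3]{BFPR} and \cite{LSh1}), where $x\in A$ has prime order $\ell$.
\begin{itemize}
\item[(E1)] If $x\in{\rm PGL}(V)$ and $s=\nu(x)$, then $|x^{G_0}|=q^{\kappa(n^2-\gamma(x))+O(n)}$ and $n^2-\gamma(x)\ge ns$. If $s\le n/2$, then $|x^{G_0}|\ge q^{2\kappa s(n-s)-O(s)}$.
\item[(E2)] If $x\notin{\rm PGL}(V)$, then $|x^{G_0}|=|G_0|^{1-1/\ell}q^{O(n)}$.
\item[(E3)] The isometry group of $V$ has $q^{O(n)}$ conjugacy classes, and at most $q^{2\kappa ns+O(s)}$ elements $y$ with ${\rm rank}(y-1)=s$.
\end{itemize}

\begin{prop}\label{p:large}
Assume large rank. Then $b(G)=2$ if $H$ lies in $\mathcal C_4$, $\mathcal C_6$ or $\mathcal C_7$, or if $H$ is imprimitive with $k\ge3$ summands, or a field extension or subfield subgroup of degree $k\ge3$.
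\end{prop}

\begin{proof}
We show that $Q(G,2)\to0$. In $\mathcal C_6$ we have $|H|=q^{o(n)}$, and all nontrivial classes have size at least $q^{n/2}$. In $\mathcal C_7$ we have $|H|=q^{O(n)}$, and $\nu(x)\ge\sqrt n$ for $1\ne x\in H\cap{\rm PGL}(V)$. In both cases the bound $Q(G,2)\le|H|^2/\min|x^{G_0}|$ suffices. In the other cases $|H|\le|G_0|^{1/3+o(1)}$, and we divide the elements into two ranges.

\smallskip
\noindent\emph{Case 1. $x\in{\rm PGL}(V)$ and $s=\nu(x)\le n/4$.} Here $x$ lifts to an isometry $y$ with ${\rm rank}(y-1)=s$. We claim that $H$ has at most $q^{(2/3+o(1))\kappa ns}$ such elements.

For subfield and field extension subgroups this is (E3), since in the latter case $y$ is linear over the larger field. If $H$ preserves a tensor decomposition with factors of dimensions $a<b$, then the components of $y$ have $\nu\le s/b$ and $\nu\le s/a$. So (E3) gives at most $q^{2\kappa ns(a^{-2}+b^{-2})+O(s)}$ elements, and $a^{-2}+b^{-2}\le1/4+o(1)$.

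Suppose $H$ is imprimitive with summands of dimension $m\le n/3$. Then $y$ is nontrivial on at most $2s$ summands, and there are $n^{O(s)}$ choices for these and their permutation. A cycle of length $j$ contributes $(j-1)m+s'$ to $s$, where $s'$ is the rank of $y^j-1$ on one of its summands. By (E3) there are at most $q^{(2\kappa m+O(1))((j-1)m+s')}$ choices for $y$ on this cycle. The claim follows.

By (E1), the contribution to $Q(G,2)$ is at most $\sum_{s\ge1}q^{(4/3-3/2+o(1))\kappa ns}=o(1)$.

\smallskip
\noindent\emph{Case 2. The remaining elements.} Here $|x^{G_0}|\ge q^{n^2/9}$. The group $H$ has a normal subgroup of index $q^{o(n^2)}$ which is a central product of classical groups, so it has $q^{o(n^2)}$ conjugacy classes. It is therefore enough to prove that
\begin{equation}\label{e:ratio}
|x^H|\le|x^{G_0}|^{5/12+o(1)}.
\end{equation}

First let $x\notin{\rm PGL}(V)$. If $\ell\ge5$, then \eqref{e:ratio} follows from (E2) and the bound on $|H|$. If $\ell\le3$, apply (E1) and (E2) to the classical factors of $H$, noting that an element of order $\ell$ in dimension $m$ has $\gamma\ge m^2/\ell$. This gives $|x^H|\le|H|^{1-1/\ell}q^{o(n^2)}$, which suffices.

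Now let $x\in{\rm PGL}(V)$. We have $\gamma(x)=\sum n_{\lambda,j}^2$, where $n_{\lambda,j}$ counts the Jordan blocks with eigenvalue $\lambda$ and size at least $j$. So $\sqrt\gamma$ is subadditive on direct sums.

Suppose that $H$ preserves a decomposition into $k$ summands of dimension $m$ over $\bar\F_q$. Give a summand fixed by $x$ the weight $\gamma$ of the restriction of $x$, and give every other summand the weight $m^2/\ell$. If $w$ is the sum of the weights, then $\gamma(x)\le kw$ by the Cauchy--Schwarz inequality. Also $|x^H|\le q^{\kappa(km^2-w)+o(n^2)}$. Thus $|x^H|\le|x^{G_0}|^{1/k+o(1)}$.

The same bound holds for subfield subgroups by (E1). Finally, for $x=x_1\otimes x_2$ we have $\gamma(x)\le b^2\gamma(x_1)$ and $\gamma(x)\le a^2\gamma(x_2)$, so $|x^H|\le|x^{G_0}|^{a^{-2}+b^{-2}+o(1)}$. This proves \eqref{e:ratio}.
\end{proof}

By \cite{KL}, every remaining geometric subgroup is a subfield subgroup of degree $2$ or appears in Table \ref{tab:2} or \ref{tab:3}.

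\begin{lem}\label{l:large3}
In large rank, $b(G)=3$ for the subgroups in Table \ref{tab:2}.
\end{lem}

\begin{proof}
We have $|H_0|^2>|G_0|$, except in the first row. There each point of $\O$ corresponds to a $2$-dimensional \'etale subalgebra of ${\rm End}(V)$. It has a generator $e$ with $e^2-e\in\F_q$, which is self-adjoint in the unitary case. Take two such elements $e,f$, and let $E$ be their common centralizer in ${\rm End}(V)$. Then $z=(e-f)^2$ lies in $E$.

If $E$ is not commutative and semisimple, then it contains a nontrivial unipotent isometry and we are done. So assume that it is. On an eigenspace of $z$ over $\bar\F_q$, the pair amounts to two maps between the eigenspaces of $e$ whose composites are the same scalar. The indecomposable summands have dimension at most $2$, and they are pairwise non-isomorphic since $E$ is commutative. Hence each eigenspace has dimension at most $6$.

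So the minimal polynomial of $z$ is squarefree of degree at least $n/6$, and the algebra generated by $z$ contains more than $(q+1)^2$ isometries. (For $q=2$, note that there are at most two linear factors.) One of them is non-scalar with determinant $1$.
\end{proof}

\subsection{Reductive subgroups in bounded rank}

\begin{prop}\label{p:red}
Assume bounded rank and case {\rm (IV)}, with $\Hb$ reductive. If $H$ is not of Chevalley type, then Theorem \ref{t:main} holds. If $H$ is of Chevalley type and $G_0$ is classical or $E_7(q)$, then $b(G)\le3$.
\end{prop}

\begin{proof}
Let $c$ be the claimed base size, with $c=3$ for Chevalley type. We postpone to Step 3 the torus normalizers in $B_2$, $G_2$, $D_4$ and $F_4$, the last four pairs displayed in (IV), and the subgroup $F_4<E_8$ for $p=3$ found in \cite{CST}.

\smallskip
\noindent\emph{Step 1. Inner automorphisms.} By \cite[Theorems 5 and 7]{BGS3}, $c$ generic conjugates of $\Hb$ intersect trivially. (If a geometric subgroup with $c=2$ is not maximal in $\G$, apply this to a maximal overgroup, since none of the subgroups with larger generic base size contains it.) Outside Chevalley type, the same theorems show that all $(c-1)$-point stabilizers are infinite, except for $(E_6,A_1A_5)$ with $p=2$. That case follows from characteristic $0$ by upper semicontinuity of dimension. By Lemmas \ref{l:transfer} and \ref{l:crit}, it remains to verify \eqref{e:crit} for $x\in\Nb\setminus\G$.

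\smallskip
\noindent\emph{Step 2. Graph automorphisms.} Put $d=\dim x^{\Hb}$. If $x$ is an involution, then $d$ is at most the dimension $\beta$ of a Borel subgroup of $\Hb$.

Let $\G={\rm PGL}_n$. Then $x$ corresponds to an alternating or a non-alternating symmetric form, and $\dim x^{\G}$ is $n(n-1)/2-1$ or $n(n+1)/2-1$, respectively. Counting the forms compatible with $\Hb$ gives these upper bounds for $d$:
$$\begin{array}{l|ccc}
\Hb&\GL_m\wr S_{n/m}&\Sp_n&O_n\\ \hline
\mbox{alternating}&nm/2-1&n^2/4&n(n-2)/4\\
\mbox{non-alternating}&n(m+1)/2-1&n(n+2)/4&n^2/4
\end{array}$$
They imply \eqref{e:crit}. For tensor product subgroups the bound $d\le\beta$ suffices, except for alternating forms and $\GL_2\otimes\GL_3$. There $d\le5$ and $\dim x^{\G}=14$.

Let $\G=D_{n/2}$ and let $x$ be an involution. Then $s=\nu(x)$ is odd and $\dim x^{\G}=s(n-s)$.
\begin{itemize}
\item For $O_m\wr S_k$, let $s_i$ be the rank of $x-1$ on the $i$-th summand if it is fixed, and put $s_i=m/2$ otherwise. Then $d\le\sum s_i(m-s_i)\le s(n-s)/k$.
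\item For $\GL_m$, the integer $m=s\ge5$ is odd and $d\le m(m+1)/2$.
\item For $O_a\otimes O_b$, let $a_1,a_2$ and $b_1,b_2$ be the dimensions of the eigenspaces on the factors. Then $d=a_1a_2+b_1b_2$ and $s(n-s)=a_1a_2(b_1^2+b_2^2)+b_1b_2(a_1^2+a_2^2)\ge5d$. The subgroup $\Sp_a\otimes\Sp_b$ is connected.
\item For a tensor power with $n=a^k$ we have $s\ge n/\max(a,4)$ and $\beta\le ka(a+2)/4$.
\end{itemize}
In each case \eqref{e:crit} follows. A triality automorphism normalizing $A_1^4$ has $d\le8$ and $\dim x^{\G}\ge14$, which is also sufficient.

Let $\G=E_6$, so $\dim x^{\G}=42$ or $26$. In the first case $d\le\beta$ suffices. In the second case, suppose $x$ inverts a torus $S$. Then $x$ pairs off the nonzero weight spaces of $S$ on ${\rm Lie}(\G)$, so at least $20$ roots vanish on $S$. In particular $\dim S\le2$, and $S$ is not generated by two orthogonal coroots. This excludes the larger classes of involutions of $\Hb$, leaving
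$$d\le16,\ 10,\ 16,\ 12,\ 8,\ 12\quad\mbox{for}\quad\Hb^0=F_4,\ D_5T_1,\ A_1A_5,\ D_4T_2,\ A_2^3,\ A_2G_2.$$
The other subgroups have $\beta\le8$. Again \eqref{e:crit} holds.

\smallskip
\noindent\emph{Step 3. The postponed cases.} Let $x\in\Nb$ have prime order and put $d=\dim x^{\Hb}$. Except in the last case below, we verify \eqref{e:crit} with $c=2$.

For the torus normalizers, an element outside $\Hb^0$ has $d\le r$ and moves more than $2r$ roots, so Lemma \ref{l:crit}(iii) applies.

For $(D_4,A_2T_2)$, the module ${\rm Lie}(\G)/{\rm Lie}(\Hb)$ is a sum of six $3$-spaces, which $\Nb/\Hb^0$ permutes as the symmetries of a hexagon. A non-central $x\in\Hb^0$ has $d=4$ and codimension at least $6$, or $d=6$ and codimension at least $12$. An element fixing none of the six spaces has $d\le8$ and codimension at least $9$. Any other element outside $\Hb^0$ has $d\le5$ and codimension at least $6$. So Lemma \ref{l:crit}(iii) applies again.

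For $(D_4,A_2)$ we have $d\le6$ and $\dim x^{\G}\ge14$. Indeed, an element of $A_2$ is centralized by a triality automorphism and is not a long root element, and a graph automorphism of $A_2$ has $\nu=3$.

For $(E_8,F_4)$ we have $d\le48$, so only the unipotent classes of dimension $58$ and $92$ need attention. Elements of order $3$ in $F_4$ have $d\le36$. A long root element of $\G$ lying in $F_4$ is a root element of $F_4$ by \cite[Proposition 1.13]{LLS}, so it has $d\le22$.

For $(F_4,B_2^2)$, regard $\Hb$ as a subgroup of $C_4$. Root elements of $\G$ have $d=4$ and $\dim x^{\G}=16$. Other involutions have $\dim x^{\G}\ge22$ and $d\le10$, apart from one class with $d=12$. That class inverts a maximal torus, so $\dim x^{\G}=28$. A semisimple element has $d\le16$, and $\dim x^{\G}$ is $30$ or at least $36$. If it is $30$, then $x$ centralizes at least six short roots, which all lie in $C_4$. So $x$ is not regular in $B_2^2$, and $d\le14$.

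Finally, take $(D_4,G_2)$, where $\Nb=G_2\times S_3$. By the principle of triality \cite[Chapter 3]{SV}, $X$ is the set of triples $(a_1,a_2,a_3)$ of octonions of norm $1$ with $(a_1a_2)a_3=1$, modulo sign changes. Here $S_3$ permutes the entries up to conjugation. The squares of the traces of a generic triple are distinct and nonzero, so its stabilizer in $\Nb$ is the subgroup $\SL_2<G_2$ fixing $a_1$ and $a_2$. Thus all two-point stabilizers are infinite. Since three generic octonions generate the algebra, $3$ is good.
\end{proof}

\section{Subgroups of Chevalley type}\label{s:chev}

It remains to decide when $b(G)=2$ for $H$ of Chevalley type. Up to $I$-conjugacy, a subgroup of plus type in a classical group or in $E_7(q)$ is unique (see \cite{KL} for the classical groups).

\subsection{Odd characteristic}

Let $q$ be odd and $H=C_G(\tau)$, and identify $\O$ with $\tau^{G_0}$. Since $G=G_0H$, the involution $\tau$ normalizes $G$.

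The maximal tori inverted by $\tau$ are conjugate under $C_{\G}(\tau)^0$, and this group induces the full Weyl group on each of them \cite{R}. By the Lang--Steinberg theorem, $\tau$ inverts a maximal torus $T$ of $I$ of any prescribed type. Since $I=G_0T$, it also inverts $I/G_0$. So the image of $C_I(\tau)$ in $I/G_0$ is an elementary abelian $2$-group, and this image contains $D/G_0$. There are therefore three possibilities:
\begin{itemize}
\item $D=G_0$;
\item $D\ne G_0$ is full;
\item $G_0=\PO_{2m}^+(q)$ with $m$ even, and $|D:G_0|=2$.
\end{itemize}

\begin{lem}\label{l:odd}
We have $b(G)=2$ if and only if $\tau$ inverts an element $t\in G_0$ of odd order with $C_G(\tau,t)=1$. For such an element, $C_G(t)$ is abelian of odd order.
\end{lem}

\begin{proof}
The stabilizer of $\tau$ and $\tau^g$ is $C_G(\tau,t)$, where $t=\tau\tau^g$. If $t$ has even order, then this contains the involution in $\langle t\rangle$. Conversely, if $\tau$ inverts an element $t\in G_0$ of odd order, then $\tau t\in\tau^{G_0}$. The last assertion holds because $\tau$ acts on $C_G(t)$ without nontrivial fixed points.
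\end{proof}

Let $\Mb$ be a $\s$-stable Levi subgroup of $\G$, with centre $\bar Z$. We call $s\in\bar Z\cap G_0$ \emph{generic} if it has odd order, $C_{\G}(s)=\Mb$, and every element of $C_A(s)$ is algebraic and centralizes $\bar Z$.

Generic elements exist in all the tori used below. In bounded rank, $|\bar Z_\s|$ will have bounded $2$-part. The condition $C_{\G}(s)=\Mb$ fails on $O(|\bar Z_\s|/q)$ elements, and each of the $O(\log q)$ unwanted automorphisms of $\bar Z_\s$ fixes $O(|\bar Z_\s|/q^{1/2})$ elements. In large rank, take $s$ to generate the odd part of each cyclic factor of $\bar Z\cap G_0$. Its eigenvalues show that $C_{\G}(s)=\Mb$. The largest factor comes from an extension of some degree $d$, and its odd part has order greater than $q^{d/2}+1$. So $p^j\equiv\pm1$ modulo this order only if $p^j$ is a power of $q^d$, which excludes the unwanted automorphisms.

\begin{prop}\label{p:simple}
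If $D=G_0$ then $b(G)=2$.
\end{prop}

\begin{proof}
It suffices to find a maximal torus $T$ of $I$ with $|T\cap G_0|=|T|/|I:G_0|$ odd. We may then assume that $\tau$ inverts $T$, and a generic $t\in T\cap G_0$ has $C_G(\tau,t)=1$. Let $q\equiv\eta\pmod4$ with $\eta=\pm1$. In each row below, one of the listed orders has the required property.
$$\begin{array}{ll}\hline
G_0&|T|\\ \hline
{\rm L}_n^\e(q)&(q^n-\e^n)/(q-\e),\ \ q^{n-1}-\e^{n-1}\\
{\rm PSp}_{2m}(q)&q^m\pm1\\
\PO_{2m}^\e(q),\ m\mbox{ odd}&q^m-\e,\ \mbox{ or }(q^{m-1}+1)(q+\e)\mbox{ if }8\mid q-\e\\
\PO_{2m}^-(q),\ m\mbox{ even}&q^m+1\\
\PO_{2m}^+(q),\ m\mbox{ even}&(q^{m-j}+\eta)(q^j+\eta),\ \mbox{ with $j=3$ if $q=3$ and $j=1$ otherwise}\\
E_8(q);\ E_7(q);\ E_6^\e(q)&\Phi_{30}(q);\ \ q^7+\eta;\ \ q^6+\e q^3+1\\
F_4(q),\ {}^3D_4(q)&q^4-q^2+1\\
G_2(q);\ {}^2G_2(q)&q^2+q+1;\ \ q+\sqrt{3q}+1\\ \hline
\end{array}$$
\end{proof}

\begin{lem}\label{l:levi}
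Let $\Mb$ be a $\s$-stable Levi subgroup whose simple factors are classical. Let $s\in Z(\Mb)_\s$ satisfy $C_{\G}(s)=\Mb$, and let $u\in\Mb_\s$ be regular unipotent. Then $C_{\G}(su)$ is inverted by a Chevalley involution in $A$.
\end{lem}

\begin{proof}
Since $\G$ is adjoint and $p$ is odd, $C=C_{\G}(su)$ is connected and abelian. Take a Chevalley involution inverting a maximal torus of $\Mb$. It inverts $Z(\Mb)$, and we claim that some $\Mb$-conjugate inverts the centralizer of $u$ in each simple factor.

In type $A$, take the inverse adjoint for a symmetric form making $u$ self-adjoint. In the other types, write the Cayley transform of $u$ in Jordan form. Take the diagonal matrix with entries $1,-1,1,\ldots$ on the large block, and $-1$ on the block of size $1$ in type $D$. This proves the claim.

The involutions in the same $\G$-coset that invert $C$ form a $\s$-stable coset of $C$, and they are all $C$-conjugate. By the Lang--Steinberg theorem, one of them is fixed by $\s$.
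\end{proof}

We will use the following description. Let $t$ be an element of odd order in $\Sp(V)$ or $\SO(V)$. Then $V$ is an orthogonal sum of orthogonally indecomposable $\langle t\rangle$-modules, of three kinds:
\begin{itemize}
\item[(a)] the semisimple part of $t$ has centralizer $\GL_k^\pm(q^d)$, in which the unipotent part $u$ is regular, and the dimension is $2dk$;
\item[(b)] a single unipotent Jordan block, of even size in $\Sp(V)$ and odd size in $\SO(V)$;
\item[(c)] two equal unipotent blocks, centralized by a subgroup $\SL_2(q)$.
\end{itemize}
In (a), if $k$ is even then $W={\rm im}(u-1)^{k/2}$ is totally singular of half the dimension.

\begin{prop}\label{p:full}
Theorem \ref{t:split} holds if $G_0$ is classical, $q$ is odd and $D\ne G_0$ is full.
\end{prop}

\begin{proof}
Suppose $b(G)=2$ and take $t$ as in Lemma \ref{l:odd}. Since $D$ contains every involution of $I$, the group $C_I(t)$ has odd order.

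Let $G_0={\rm L}_n^\e(q)$, so $n$ is even. A lift of $t$ is indecomposable on $V$ (orthogonally, if $\e=-$), for otherwise $-1$ on a summand centralizes it. So its semisimple part has centralizer $\GL_k^\pm(q^d)$ with $n=dk$, and its unipotent part $u$ is regular there. The centre of this group has order $(q^d-\e^d)/(q-\e)$ modulo scalars. Hence $d$ is odd and $k$ is even. Since $\tau$ inverts $u$, the space ${\rm im}(u-1)^{k/2}$ gives a totally singular $n/2$-space in the orthogonal geometry defined by $\tau$. So $H$ is of plus type. If $n$ is a power of $2$, then $d=1$ and $t$ is regular unipotent.

Let $G_0$ be symplectic or orthogonal, and lift $t$ to an element of odd order. No proper nonzero orthogonal $\langle t\rangle$-summand of $V$ has even dimension. Also $V$ is not of kind (a) or (c), since then $|C_I(t)|$ would be even. So $t$ is unipotent, with one block in the symplectic case and two odd blocks in the orthogonal case. If both blocks have size at least $3$, then $C_{G_0}(t)$ is non-abelian: the Cayley transform of $t$ on the larger block does not commute with all the nilpotent skew-adjoint module maps between the blocks. So $t$ is regular unipotent. Then $\tau$ normalizes the unique Borel subgroup containing $t$, and $H$ is of plus type.

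Next we show that $G=D$ whenever $t$ is regular unipotent. These elements form one $I$-class, so $C_A(t)$ maps onto $A/I$. The involutions in $\tau I$ inverting $t$ form one $C_I(t)$-class, and $\tau I$ is central in $A/I$. By the Frattini argument, $C_A(\tau,t)$ maps onto $A/I$. Given $g\in H$, choose $x\in C_A(\tau,t)\cap gI$. Then $g^{-1}x\in C_I(\tau)\le D$, so $x\in G$ and thus $x=1$. Hence $H\le I$ and $G=D$.

Conversely, let $H$ be of plus type. If $G=D$, apply Lemma \ref{l:levi} with $\Mb=\G$. If $G_0={\rm L}_n^\e(q)$ and $n=dk$ with $d\ge3$ odd, apply it with $\Mb_\s$ of type $\GL_k^\e(q^d)$ and $s$ generic, so that $C_A(su)\le I$. In both cases we obtain a Chevalley involution inverting the odd order group $C_I(su)$. By the arguments above it is of plus type. After conjugating in $I$ it equals $\tau$, and so $b(G)=2$.
\end{proof}

\begin{prop}\label{p:mid}
Theorem \ref{t:split} holds if $G_0=\PO_{2m}^+(q)$, $q$ is odd, $m$ is even and $|D:G_0|=2$.
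\end{prop}

\begin{proof}
Here $I/G_0\cong 2^2$. Two cosets consist of similarities with non-square multiplier, and a reflection interchanges them. If $m=4$, we may use triality to assume $D={\rm PSO}(V)$. So $G$ acts semilinearly on $V$ in all cases. If $H$ is of type $O_m^-(q)\wr S_2$, then $\langle G_0,\tau\tau_+\rangle={\rm PSO}(V)$, as we see by comparing spinor norms.

Suppose that Theorem \ref{t:split}(ii) holds and that $t$ is as in Lemma \ref{l:odd}. Then $4$ does not divide $|C_I(t)|$. We claim that $C_{{\rm PSO}(V)}(t)$ has odd order. This is clear if $D={\rm PSO}(V)$. Otherwise $\tau$ has non-square multiplier. Since $t$ is also inverted by an isometry, it is centralized by a similarity with non-square multiplier. We can choose this similarity in $I$: adjust it by $-1$ on an odd-dimensional summand if there is one, and otherwise construct it on each summand of kind (a) or (c). So $C_{{\rm PSO}(V)}(t)$ has index $2$ in $C_I(t)$, which proves the claim.

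As in the previous proof, it follows that $V$ is of kind (a). If $k$ were odd, then $d$ would be even and the centralizer would be $\GL_k(q^d)$, so $4$ would divide $|C_I(t)|$. Hence $k$ is even. The centre of $\GL_k^\pm(q^d)$, extended by similarities and taken modulo scalars, has order $2$ modulo $4$. Its involution $y$ has non-square multiplier.

Both $\tau$ and $\tau y$ are Chevalley involutions stabilizing $W$. The one with square multiplier is therefore of plus type, and it must be $\tau y$. So $y\in\tau\tau_+G_0\subseteq D$, a contradiction. Thus $b(G)=3$.

Now suppose that (ii) fails. Apply Lemma \ref{l:levi} with $s$ generic and $\Mb_\s$ of type $\GL_2^\pm(q^{m/2})$, where the sign is chosen so that $q^{m/2}\mp1\equiv2\pmod4$. With $y$ as above, we obtain two Chevalley involutions inverting $su$. One is of plus type and the other is of type $O_m^+(q^2)$, and for both the two-point stabilizer is $G\cap\langle y\rangle$. We are free to conjugate by a reflection. So if $H$ has either of these types, we can arrange that $\tau$ is one of the two involutions and $y\notin D$.

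This leaves type $O_m^-(q)\wr S_2$ with $D\ne{\rm PSO}(V)$. Then $G$ contains no graph automorphism, since it normalizes $D$. Write $V=V_1\perp V_2$, where both spaces have minus type and $\dim V_1=4$. Let $t$ be regular unipotent on $V_1$, and generic in a torus of order $q^{m-2}+1$ on $V_2$. On each $V_i$, the element $t$ is inverted by an involution whose eigenspaces have equal dimension and opposite types. With a suitable choice of signs, their sum is $I$-conjugate to $\tau$. The two-point stabilizer in $I$ is generated by $-1_{V_2}$. This lies in ${\rm PSO}(V)\setminus G_0$, so it is not in $D$.
\end{proof}

\subsection{Degeneration to a Levi subgroup}

To treat all characteristics together, we define a \emph{grading} of a connected reductive group $\Lb$ to be a homomorphism $\mu$ from the group scheme $\boldsymbol\mu_2$ to a maximal torus of $\Lb$. If $p\ne2$, this is an element of order at most $2$. If $p=2$, it is an element $h\in{\rm Lie}(\Lb)$ with $h^{[2]}=h$.

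Up to conjugacy, a grading is given by a cocharacter modulo $2$. So it is defined over $\mathbb Z$, as is the identity component of its centralizer, and the components of the centralizer are represented in the Weyl group. Put $a(\mu)=\dim\mathfrak l_0-\dim\mathfrak l_1$, where $\mathfrak l_0$ and $\mathfrak l_1$ are the weight spaces of $\mu$ on ${\rm Lie}(\Lb)$. We always have $a(\mu)\ge-{\rm rank}\,\Lb$. If $G_0=E_7(q)$ or $q$ is even, then $\O$ is a class of gradings of $\G$ for which equality holds.

\begin{lem}\label{l:spec}
Let $\mu,\mu'$ be gradings of a connected reductive group $\Lb$ of rank $r$, with common centralizer $S$. Let $\tau,\tau'$ be a generic pair in the corresponding classes of $\Lb(\mathbb C)$.
\begin{itemize}
\item[{\rm (i)}] $\dim S\ge(2r+a(\mu)+a(\mu'))/4$.
\item[{\rm (ii)}] Suppose the $\Lb$-orbit of $(\mu,\mu')$ is closed. If a component of $C(\tau)$ meets a component of $C(\tau')$, then the corresponding components of $C_{\Lb}(\mu)$ and $C_{\Lb}(\mu')$ meet.
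\end{itemize}
\end{lem}

\begin{proof}
Over $\mathbb C$, let $n_+$ and $n_-$ be the dimensions of the subspaces of the Lie algebra on which both involutions act as $1$, and as $-1$. An invariant form shows that $n_+-n_-=(a(\mu)+a(\mu'))/2$. Also $n_++n_-=\dim C(\tau\tau')\ge r$. This gives (i) over $\mathbb C$, and upper semicontinuity gives it in general.

For (ii), let $K,K'$ be the connected centralizers of representatives of the two classes in a fixed maximal torus, and let $w,w'$ represent the given components. All of these are defined over $\mathbb Z$. The hypothesis says that $wx{w'}^{-1}\in KxK'$ for generic $x\in\Lb(\mathbb C)$. So $x\mapsto wx{w'}^{-1}$ acts trivially on $\mathbb Z[\Lb]^{K\times K'}$. By Seshadri's theorem \cite{Se}, this ring separates the closed $(K,K')$ double cosets in every characteristic. Hence the map preserves each closed double coset, as required.
\end{proof}

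\begin{lem}\label{l:deg}
Let $\mu,\mu'$ be $\s$-fixed gradings of a connected semisimple group $\G$, with finite common centralizer $\Sigma$. Let $\Pb=\Ub\Lb$ be a $\s$-stable parabolic subgroup containing them. Let $\mu_L,\mu_L'$ be their images in $\Lb$, with common centralizer $S$ in $\Lb$.
\begin{itemize}
\item[{\rm (i)}] If $S^0\le S_2<S_1\le S$ are $\s$-stable and $|S_1:S_2|=2$, then $\Sigma\cap\Pb$ contains a nontrivial $\s$-fixed element with image in $S_1$.
\item[{\rm (ii)}] If $\Pb$ is minimal subject to the hypotheses, then $(\mu_L,\mu'_L)$ has a closed $\Lb$-orbit.
\end{itemize}
Part {\rm (i)} also holds in $O(V)$, with $\Pb$ the stabilizer of a totally singular flag.
\end{lem}

\begin{proof}
The group $\Ub S$ acts on the irreducible variety $Y=\mu_L^{\Ub}\times(\mu_L')^{\Ub}$, which contains $(\mu,\mu')$. Since $\Sigma$ is finite, Lemma \ref{l:spec}(i) gives $a(\mu)=a(\mu')=-r$. If $u_0,u_1$ are the dimensions of the weight spaces of $\mu_L$ on ${\rm Lie}(\Ub)$, then $2(u_1-u_0)=r+a(\mu_L)$ and $\dim\mu_L^{\Ub}=u_1$. The same holds for $\mu'$. By Lemma \ref{l:spec}(i) again,
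$$\dim Y-\dim\Ub=(2r+a(\mu_L)+a(\mu_L'))/4\le\dim S.$$
As $(\mu,\mu')$ has finite stabilizer, its $\Ub S^0$-orbit is open in $Y$. There is only one open orbit, so $S$ preserves it. Thus $\Sigma\cap\Pb$ maps onto $S/S^0$.

Let $\Sigma_i$ be the preimage of $S_i$ in $\Sigma\cap\Pb$. The map $x\mapsto x^{-1}\s(x)$ sends the finite group $\Sigma_1$ into its proper subgroup $\Sigma_2$. So it is not injective, which proves (i).

If the orbit in (ii) were not closed, then Kempf's theorem \cite{Ke} would place the pair in a proper $\s$-stable parabolic subgroup of $\Lb$, contrary to minimality.
\end{proof}

\begin{prop}\label{p:e7}
Let $G_0=E_7(q)$ and $D=I$. If $H$ is of minus type then $b(G)=3$. If $H$ is of plus type and $q$ is odd, then $b(G)=2$.
\end{prop}

\begin{proof}
Let $H$ be of minus type and take $\mu,\mu'\in\O$. We may assume that their common centralizer is finite. Choose $\Pb$ minimal in Lemma \ref{l:deg}. The group $\Lb$ is split, and a grading in a split torus is of plus type. So, by Lang's theorem, $C_{\Lb}(\mu_L)$ meets the non-identity component of $C_{\G}(\mu_L)=A_7.2$. The same is true of $\mu'_L$. By Lemma \ref{l:deg}(i), it suffices to show that $S$ meets this component. By Lemma \ref{l:spec}(ii), we may work with a generic pair $\tau,\tau'$ over $\mathbb C$.

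Pass to the simply connected group, whose centre is generated by $\zeta=(\alpha_2^\vee\alpha_5^\vee\alpha_7^\vee)(-1)$. We know that each of the equations $[g,\tau]=\zeta$ and $[g,\tau']=\zeta$ has a solution in $\Lb'$, and we need a common solution. This can be found one simple factor at a time. The factors in which $\zeta$ has a nontrivial component have type $A_1$, $A_3$, $A_5$, $D_4$, $D_5$, $D_6$ or $E_7$.

Suppose $\tau$ and $\tau'$ are conjugate in the adjoint group of the factor. There a generic pair has the form $(\tau,\tau x)$, with $x$ in a torus which is maximal among those inverted by $\tau$. The $2$-torsion of this torus meets every component of $C(\tau)$ \cite{R}, so it provides a common solution. The solvability of the two equations forces conjugacy in types $A$ and $E_7$.

In types $D_4$ and $D_5$, factor out the component of $\zeta$ to obtain $\SO_8$ or $\SO_{10}$. Both elements have disconnected centralizers there, so they are non-scalar involutions. A generic pair acts as two reflections on some non-degenerate plane, and $-1$ on this plane is a common solution.

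In type $D_6$, the only other possibility is that $\tau$ and $\tau'$ have connected centralizers $\SO_6^2$ and $\GL_6$ in $\SO_{12}$. The eigenvalues of $\tau\tau'$ fall into three sets $\{\pm\lambda^{\pm1}\}$, so the pair lies in $\SO_4^3$. In each $\SO_4$, the element $\tau'$ centralizes one $\SL_2$ factor. In each of the other three factors, choose an element anticommuting with the components of both $\tau$ and $\tau'$. Their product has the same nontrivial central commutator with $\tau$ and $\tau'$. For $\tau'$ there is only one such commutator, so it is $\zeta$. This proves the first assertion.

Now let $q$ be odd. In a subgroup of type $A_1(q^3)\times{}^3D_4(q)$, take a torus of order $q^4-q^2+1$ in the second factor. Its centralizer is a Levi subgroup $\Mb=A_1^3T_4$. For generic $s$, Lemma \ref{l:levi} gives a Chevalley involution inverting $C_A(su)$, which has odd order. By the first assertion, this involution is of plus type. The second assertion follows.
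\end{proof}

\subsection{Characteristic two}

Let $q$ be even, so that $D=I=G_0$. If $G_0=\O_{2m}^\e(q)$, then $m$ is even and a point of $\O$ is a pair $\{e,e+1\}$. Here $e$ is the projection onto a non-degenerate $m$-space in $V\otimes\bar\F_q$. We have $\s(e)=e$ for the types $O_m^\pm(q)\wr S_2$, and $\s(e)=e+1$ for type $O_m^\e(q^2)$.

Given two such projections, $z=(e+f)^2$ commutes with both. The element $ef+fe$ interchanges the eigenspaces of $e$, and those of $f$, and its square is $z^2+z$. By a \emph{swap} we mean an isometry conjugating $(e,f)$ to $(e+1,f+1)$.

\begin{prop}\label{p:lower2}
Let $G_0=\O_{2m}^\e(q)$. Any two points of $\O$ are fixed by a nontrivial element of $O(V)$. If $H$ is of minus type, then this element can be chosen in $G_0$.
\end{prop}

\begin{proof}
Let $\Sigma$ be the stabilizer of the two points in the algebraic orthogonal group. First assume that $\Sigma$ is finite, and allow any even dimension. We show that a nontrivial element of $O(V)$ is a swap or commutes with $e$ and $f$. For type $O_m^-(q)\wr S_2$ we will find one in $\O(V)$ commuting with $e$ and $f$, and for type $O_m^\e(q^2)$ we will find one in $\O(V)$.

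Write $V=V'\perp V''$, with $z^2+z$ invertible on $V'$ and nilpotent on $V''$. Build a maximal flag of invariant totally singular $\F_q$-subspaces, first in $V'$ and then in $V''$. Its stabilizer has Levi factor $\prod\GL(W_i)\times O(V_0)$. Lemmas \ref{l:spec}(ii) and \ref{l:deg} apply, and there are four cases.

\emph{Case 1. Both $e$ and $f$ have eigenspaces of equal dimension on $V_0$ and on every $W_i$.} This holds for type $O_m^\e(q^2)$. Over $\mathbb C$, a generic pair acts on each of these spaces as a sum of pairs of reflections of planes. So some element of the connected Levi factor anticommutes with both involutions. Hence $S$ contains a swap lying in $\SO(V)$. We let $S_1$ consist of the elements of $S\cap\SO(V)$ that are swaps or commute with $e$ and $f$, and $S_2$ of the latter.

\emph{Case 2. $\s(e)=e$, and neither $e$ nor $f$ is scalar on $V_0$.} This holds for type $O_m^-(q)\wr S_2$, because all four eigenspaces on $V_0$ have minus type. Over $\mathbb C$, take $-1$ on a non-degenerate plane on which both involutions are reflections. It has determinant $-1$ on each eigenspace. We let $S_1$ consist of the elements of $S\cap\SO(V)$ commuting with $e$ and $f$, and let $S_2$ be the kernel of the Dickson invariant on $eV_0$.

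\emph{Case 3. $V_0\ne0$, and $e$ or $f$ is scalar on $V_0$.} Then a transvection of $V_0$ commutes with both. We use the Dickson invariant on $V_0$.

\emph{Case 4. $\s(e)=e$, $V_0=0$ and $V''\ne0$.} The last step of the flag is $1$-dimensional. Deleting it gives a plane $V_0$ on which $e$ and $f$ are scalars, and we argue as in Case 3.

These cases are exhaustive, since $V_0=V''=0$ falls under Case 1.

Now suppose that $\Sigma$ is infinite. We are done unless $\Sigma^0$ has no nontrivial $\s$-fixed point, in which case $q=2$ and $\Sigma^0$ is a split torus. Its weight spaces give a decomposition of $V$ as the orthogonal sum of $V_1=C_V(\Sigma^0)$ and spaces $W\oplus W^*$. The pair has finite stabilizer on $V_1$.

The automorphism group of each $\langle e,f\rangle$-module $W$ is connected and embeds in $\Sigma^0$, so it consists of scalars. Hence $z$ acts on $W$ as $0$ or $1$. It follows that $W$ is $1$-dimensional, or a non-split extension of two $1$-dimensional modules. In particular $e$ has an eigenvector over $\F_2$, so $\s(e)=e$.

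For type $O_m^-(q)\wr S_2$, the eigenspaces on $V_1$ still have minus type. We extend the element found on $V_1$ by the identity.

For plus type, a $1$-dimensional $W$ gives a transvection commuting with $e$ and $f$. If $W$ is $2$-dimensional, then adding $1$ to $e$ and $f$ transforms it into $W^*$, so $W\oplus W^*$ admits a swap. On $V_1$ there is a swap, or a nontrivial isometry commuting with $e$ and $f$. We combine the former with the swaps on the other summands, or extend the latter by the identity.
\end{proof}

For $m=4$ we can apply this to the three triality conjugates of $O(V)$. So if a pair of points is a base for $G_0$, then its stabilizer in $A$ covers the whole group $S_3$ of graph automorphisms. This proves that $b(G)=3$ in Theorem \ref{t:split}(iv) for all $m$.

The constructions rest on a calculation in $\SL_2$. For rank one idempotents $e,e'\in M_2(\bar\F_2)$, put $x=\det(e+e')$, so that $(e+e')^2=x$. Every value of $x$ occurs over the field it generates, and $x^2+x$ depends only on the two pairs of eigenlines. We use two configurations:
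\begin{itemize}
\item \emph{special}: $x=0$ and the pairs of eigenlines have exactly one line in common. The stabilizer of the two pairs in $\SL_2$ is trivial.
\item \emph{general}: $x\ne0,1$. The stabilizer has order $2$, and its involution interchanges the two lines in each pair.
\end{itemize}

\begin{prop}\label{p:upper2}
If $G_0=\O_{2m}^+(q)$, $H$ is of plus type and $G$ contains no graph automorphism, then $b(G)=2$.
\end{prop}

\begin{proof}
Let $K$ be the extension of $\F_q$ of degree $m/2-1$, and choose $x\in K$ such that $x^2+x$ generates $K$ over $\F_2$. Write $V=V_1\perp V_2$, where $V_1=\F_q^2\otimes\F_q^2$ and $V_2=K^2\otimes K^2$, the latter with the trace form. On each summand let
$$e=e_1\otimes1+1\otimes e_2,\qquad f=e_1'\otimes1+1\otimes e_2'.$$
On $V_1$, take both pairs $(e_i,e_i')$ special. On $V_2$, take one special and the other general with parameter $x$. Then $z^2+z$ is $0$ on $V_1$ and $x^2+x$ on $V_2$.

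A semilinear isometry $g$ fixing the two points commutes with $z^2+z$. So it preserves $V_1$ and $V_2$ and is $K$-linear on $V_2$. In particular, it is linear. On $V_1$ the stabilizer in $\SL_2(q)^2$ is trivial, so $g$ acts there as the identity or as a transvection interchanging the tensor factors. In either case it commutes with $e$. On $V_2$ the only nontrivial possibility is a swap, which is now excluded.

Thus the stabilizer in the semilinear group is generated by a transvection. If $m=4$, it follows that the stabilizer in $A$ is a group $S_3$ of algebraic elements. In all cases it meets $G$ trivially.
\end{proof}

\begin{prop}\label{p:code}
If $G_0$ is $G_2(q)$, ${}^3D_4(q)$, $E_7(q)$ or $E_8(q)$ with $q$ even, and $H$ is of plus type, then $b(G)=2$.
\end{prop}

\begin{proof}
We have $H=C_G(h)$, where $h$ is the element of the standard Cartan subalgebra on which every simple root takes the value $1$. Let $\beta_1,\ldots,\beta_r$ be the orthogonal roots obtained by repeatedly taking highest roots of orthogonal complements. They all have odd height, so $\beta_i(h)=1$. Let $\Lb=A_1^r$ be the corresponding subgroup.

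Let $Y$ be the cocharacter lattice, and define the binary code
$$C=\Big\{(c_i)\in\F_2^r:\sum c_i\beta_i^\vee\in2Y\Big\}.$$
A product of reflections in the $\beta_i$ fixes $h$ if and only if it corresponds to a word of $C$. The code is the repetition code for $G_2$, the even weight code for $D_4$, the Hamming code for $E_7$, and the extended Hamming code for $E_8$. For each root $\alpha\ne\pm\beta_i$, the vector $(\langle\alpha,\beta_i^\vee\rangle)_i$ is a nonzero word of $C^\perp$.

Take $g=(g_i)\in\Lb_\s$ and $h'=h^g$. In the $i$-th factor, $h$ and $h'$ determine a pair of idempotents, with parameter $x_i$ say. Since the factors commute,
$$z=(h+h')^{[2]}=\sum_ix_i\,d\beta_i^\vee(1).$$

If $\G\ne D_4$, let $J$ be an information set for $C$. Its complement is then an information set for $C^\perp$. If $\G=D_4$, let $J$ consist of the index fixed by triality. Take the special configuration for $i\in J$, and general configurations for $i\notin J$. For ${}^3D_4(q)$, the three general parameters are conjugates in $\F_{q^3}$.

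Since $q$ is large, we can choose the parameters so that:
\begin{itemize}
\item $\sum w_ix_i\ne0$ for every nonzero $w\in C^\perp$;
\item the elements $x_i^2+x_i$ with $i\notin J$ are distinct and nonzero;
\item no field automorphism acting nontrivially on $\F_q$ preserves the set of these elements.
\end{itemize}

The first condition gives $C_{\G}(z)^0=\Lb$. So an element $y\in A$ fixing $h$ and $h'$ normalizes $\Lb$. By the other two conditions, $y$ is algebraic and normalizes each factor with $i\notin J$. It then normalizes every factor. This is clear for $G_2$ and $D_4$. For $E_7$ and $E_8$, it holds because $y$ fixes every word of $C^\perp$ and these words separate the coordinates. Hence $y\in\Lb$.

By the calculation in $\SL_2$, the stabilizer of $h$ and $h'$ in $\Lb$ is isomorphic to the group of words of $C$ vanishing on $J$. This is trivial unless $\G=D_4$. In that case it is a four-group, whose involutions are permuted cyclically by $\s$. So $y=1$.
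\end{proof}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:split}}

For $q$ odd, Propositions \ref{p:simple}, \ref{p:full}, \ref{p:mid} and \ref{p:e7} decide when $b(G)=2$ for $H$ of Chevalley type. For $q$ even, this is done by Propositions \ref{p:e7}--\ref{p:code} and the comment after Proposition \ref{p:lower2}. Whenever $b(G)>2$, the socle is classical or $E_7(q)$, so $b(G)=3$ by Section \ref{s:nonpar}. This proves Theorem \ref{t:split}.

The other point stabilizers are covered by the reductions in Section \ref{s:pre}, Proposition \ref{p:par}, Lemmas \ref{l:sub} and \ref{l:large3}, and Propositions \ref{p:large} and \ref{p:red}. So there is no infinite sequence of counterexamples, and Theorem \ref{t:main} follows. \qed

\end{document}
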